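\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\F{\mathfrak F}
\def\h{\mathfrak h}
\def\M{\mathbb M}
\def\R{\mathbb R}
\def\e{\mathsf e}
\def\L{\Lambda}
\def\wH{\widehat H}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title{On the self-adjointness of the sine-Gordon Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H_0$ be the Hamiltonian of the free scalar field in one space dimension and let
$V_\L=\int g(x):\!\cos\beta\phi_\L(x)\!:dx$ be the sine-Gordon interaction with momentum cutoff $\L$.
We prove that, for any $\lambda\ne0$, there are constants $E_\L$ such that
$H_0+\lambda V_\L+E_\L$ converges to a self-adjoint operator in Fock space if and only if
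$\beta^2<6\pi$. In this range the convergence holds in norm resolvent sense and the limit $H$ is
bounded from below. It is built in two steps, as a singular perturbation of $H_0$ in factorized form
followed by a form bounded one, and this gives its form domain explicitly. For $4\pi\le\beta^2<6\pi$,
where the vacuum energy diverges, the form domains of $H$ and $H_0$ intersect in $\{0\}$.
The results cover the massive field on the line and the massive or massless field on a circle.
\end{abstract}

\maketitle

\section{Introduction}

The sine-Gordon model with a space cutoff $g$, formally given by
\[
H_0+\lambda\int g(x):\!\cos\beta\phi(x)\!:\,dx\,,
\]
has been under control for $\beta^2<4\pi$ since the work of Fr\"ohlich \cite{F} and of Fr\"ohlich and
Seiler \cite{FS}; see \cite{BFR} for a real time construction in the same range. At $\beta^2=4\pi$ the
second order vacuum energy diverges, and this value is still quoted as the point beyond which the
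Hamiltonian needs a short distance cutoff (see \cite{T}). The excluded values are of physical interest.
For a massive field, $\beta^2=4\pi$ is the bosonized massive Schwinger model \cite{CJS}. For the
massless field on a circle, $\beta^2>4\pi$ is the repulsive regime of the model, whose spectrum is
computed numerically from truncated Hamiltonians (see, e.g., \cite{FRT}).

Much more is known on the Euclidean side. Ultraviolet stability holds for all $\beta^2<8\pi$ (see
\cite{BGN}, \cite{NRS}, \cite{DH}), and the measure has been studied in detail for $\beta^2<6\pi$ in
\cite{BB}, \cite{GM} and, in finite volume, for $\beta^2<48\pi/7$ in \cite{M}. However, a Hamiltonian
reconstructed from a functional integral acts in an abstract Hilbert space. These results do not tell
whether Fock space suffices, nor whether the cutoff Hamiltonians converge as operators.
Renormalization group equations for the latter are derived in \cite{LV}, but we know of no theorem on
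their convergence for $\beta^2\ge4\pi$.

Here we settle this question for every $\beta$ and every coupling $\lambda$. If $\beta^2<6\pi$, the
cutoff Hamiltonians $H_\L$, shifted by the second order vacuum energy $E_\L$, converge in norm
resolvent sense (Theorem \ref{main}). If $\beta^2\ge6\pi$ and $\lambda\ne0$, no choice of constants
makes them converge, even in strong resolvent sense and along a subsequence (Theorem \ref{no}). Thus the
Fock space theory ends at $6\pi$, strictly between $4\pi$ and the end $8\pi$ of the Euclidean theory.

The strategy is taken from Posilicano's construction \cite{P} of Hamiltonians of the kind $H+A^*+A$,
which builds on \cite{LS}. There the limit operator has the form $\wH_0+T$. The first term is a singular
perturbation of $H$ which factorizes as $(1-G^*)H(1-G)$, with $G=-(AH^{-1})^*$, and it is the limit of
$H+A_n^*+A_n+A_nH^{-1}A_n^*$ with no counterterm. The second term is the limit of
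$E_n-A_nH^{-1}A_n^*$, and it only has to be small relative to the first one, not relative to $H$ (see
\cite[Theorem 3.10]{P}). The sine-Gordon interaction contains all powers of the creation and annihilation
operators, and we do not try to fit it into the hypotheses of \cite{P}. We keep the two steps and replace
$1-G$ by multiplication by $e^{-F}$, where $F$ is essentially $-\lambda H_0^{-1}V$. Writing
$H_0=\frac12\nabla^*\nabla$, this gives
\[
H_\L+E_\L=\wH_\L+T_\L\,,\qquad
\wH_\L=\tfrac12\,e^{-F_\L}\nabla^*e^{2F_\L}\nabla e^{-F_\L}\,,
\]
where $T_\L$ equals $E_\L-\frac12|\nabla F_\L|^2$ up to a uniformly bounded term. The convergence of
$\wH_\L$ follows from an intertwining relation between $\wH_\L$ and its limit. The control of $T_\L$
reduces, by one integration by parts, to an estimate on a Coulomb gas with at most three charges. No
expansion to all orders is needed.

Several other ingredients are borrowed. Exponential dressings go back to Glimm \cite{Gl}, and $\wH_\L$ is an
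energy form in the sense of \cite{AHS}; a similar substitution is used for the Anderson model in
\cite{HL}. The passage from exponential moments to form bounds is that of Gross \cite{Gr}. The
cancellation for neutral pairs of charges is the one used in the Euclidean theory in \cite{BK},
\cite{BB}.

In Section 2 we fix the setting and prove two general results, one on form bounds and one on resolvent
convergence. In Section 3 we construct $\wH$ (Theorem \ref{first}) and then $H$ (Theorem \ref{main}), and
we show that $H$ is singular with respect to $H_0$ when $\beta^2\ge4\pi$ (Corollary \ref{sing}).
Subsection \ref{thr} deals with $\beta^2\ge6\pi$. We use sharp momentum cutoffs throughout. We do not
treat the removal of the space cutoff, nor the construction of a Hamiltonian in a non-Fock
representation for $6\pi\le\beta^2<8\pi$.

\subsection{Notations.}
\begin{itemize}
\item $\M$ is the line or a circle, and $|x|$ is the distance of $x\in\M$ from the origin;
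\item $dk$ is the Plancherel measure on the dual of $\M$ (a multiple of the counting measure if $\M$ is a
circle), and $\langle k\rangle:=(1+k^2)^{1/2}$;
\item $\h_s$ is the Sobolev space with norm $|f|_s^2=\int\langle k\rangle^{2s}|\hat f|^2dk$; we write
$\h:=\h_0$, $|f|:=|f|_0$ and $f\cdot f':=\int ff'dx$;
\item $\chi_\L$ is the projection in $\h$ onto the modes $|k|\le\L$, and always $\L\ge1$;
\item $Q(L)$ and $L[\psi]$ are the form domain and the quadratic form of $L$;
\item $\|\cdot\|_p$ is the $L^p(\mu)$ norm of a scalar or $\h$-valued function, and $\|\cdot\|:=\|\cdot\|_2$;
\item the constants in $\lesssim$, $\asymp$, $O(1)$, and those denoted by $c$, may depend on the parameters
of the model and on fixed exponents, but not on cutoffs, times or integration variables.
\end{itemize}

\section{Form bounds and a resolvent formula.}

\subsection{The free field}
We consider either $\M=\R$ and $m>0$, or a circle $\M$ and $m\ge0$. Let $\beta>0$ and
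$\omega:=(k^2+m^2)^{1/2}$. If $m>0$, $\mu$ is the centered Gaussian measure with covariance
$(2\omega)^{-1}$, so that $\F:=L^2(\mu)$ is the Fock space in the Schr\"odinger representation. If $m=0$,
the nonconstant modes of $\phi$ have this Gaussian law, while the mean value of $\phi$ is independent of
them and uniform on $\R/(2\pi/\beta)\mathbb Z$.

By a \emph{trigonometric polynomial} we mean a linear combination of exponentials $e^{i\phi(f)}$, where
$f\in\h$ is real, $\hat f$ has compact support and, if $m=0$, $\int f\in\beta\mathbb Z$. We call a function
\emph{regular} if it is an absolutely convergent integral of such exponentials, with $f$ ranging in a
bounded subset of some $\chi_\L\h$. The gradient is defined by $\nabla e^{i\phi(f)}=ife^{i\phi(f)}$. For
$0\le\sigma\le1$, let $N_\sigma$ be the self-adjoint operator given by the closure of the form
\[
N_\sigma[\psi]:=\frac12\int|\nabla\psi|^2_{(\sigma-1)/2}\,d\mu\,,
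\qquad\text{and set}\quad N:=N_0\,,\quad H_0:=N_1\,.
\]
The space $Q(N_\sigma)$ consists of the $\psi\in Q(N)$ for which this integral is finite. If $m>0$, then
$N_\sigma=d\Gamma(\omega\langle k\rangle^{\sigma-1})$; so $H_0$ is the free Hamiltonian and $N$ is
comparable with the number operator. In all cases $P_t:=e^{-tH_0}$ is given by Mehler's formula
\be\label{mehler}
P_te^{i\phi(f)}=\exp\Big(-\frac12\int_0^t|e^{-t'\omega}f|^2dt'\Big)\,e^{i\phi(e^{-t\omega}f)}\,.
\ee
In particular, the trigonometric polynomials are a core for $H_0$. Regular functions are bounded, have
bounded gradients and belong to the domain of $H_0$.

Let $\Pi_\L$ be the conditional expectation given the modes $|k|\le\L$, that is, the projection onto the
vacuum of the other modes. It commutes with $P_t$ and with derivatives along $\chi_\L\h$, and
\be\label{gap}
\L^\sigma(1-\Pi_\L)\lesssim N_\sigma\,.
\ee

We say that a real function $W$ is \emph{$(M,v)$-subgaussian} if
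\[
\int e^{\theta W}d\mu\le e^{M|\theta|+v\theta^2/2}\qquad\text{for all }\theta\in\R\,.
\]
By Fatou's lemma this property passes to $L^2$ limits. We use the following standard facts (see \cite{Gr},
\cite[Chapter 5]{BGL}). The measure $\mu$ satisfies the logarithmic Sobolev inequality
$\mathrm{Ent}_\mu(|\psi|^2)\le cN[\psi]$. Hence, for any measurable $G\ge0$,
\be\label{lsi}
\int G|\psi|^2d\mu\le cN[\psi]+\|\psi\|^2\log\int e^Gd\mu\,.
\ee
It also follows that, for $W$ real and regular,
\be\label{herbst}
\Big\|W-\int Wd\mu\Big\|\lesssim\|\nabla W\|\,,\qquad
W-\int Wd\mu\ \text{ is $(0,c\|\nabla W\|_\infty^2)$-subgaussian}\,.
\ee
Finally, the modes $|k|>\L$ are Gaussian with covariance at most $1/(2\L)$, so that
\be\label{conc}
\Pi_\L e^{\theta(W-\Pi_\L W)}\le\exp\Big(\frac{\theta^2}{4\L}\,\|(1-\chi_\L)\nabla W\|_\infty^2\Big)\,.
\ee

\begin{lemma}\label{sub}
1) If $W$ is $(M,v)$-subgaussian and $\psi\in Q(N)$, then
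\[
\|W\psi\|\le M\|\psi\|+c\sqrt v\,\|(N+1)^{1/2}\psi\|\,.
\]
2) If $W$ is real and regular, then, for any $\epsilon>0$, it is $(M,v)$-subgaussian with
\[
M=\|P_\epsilon W\|_\infty\,,\qquad v=\int_0^\epsilon\|\nabla P_\tau W\|_\infty^2\,d\tau\,.
\]
\end{lemma}
\begin{proof}
1) By Chebyshev's inequality, $\mu(|W|>M+y)\le2e^{-y^2/2v}$ for $y>0$. Hence $G:=(|W|-M)_+^2/4v$ satisfies
$\int e^Gd\mu\le3$, and \eqref{lsi} applies.

2) It suffices to integrate over $\tau\in(0,\epsilon)$ the inequality
\[
-\frac{d}{d\tau}\int e^{\theta P_\tau W}d\mu
=\frac{\theta^2}2\int|\nabla P_\tau W|^2e^{\theta P_\tau W}d\mu
\le\frac{\theta^2}2\,\|\nabla P_\tau W\|_\infty^2\int e^{\theta P_\tau W}d\mu\,.\qedhere
\]
\end{proof}

\subsection{Perturbations of a convergent family}
The next result is a quadratic form counterpart of the last step in \cite[Theorem 3.10]{P}. The form
domains of the operators $L_\L$ need not be related to that of their limit.

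\begin{theorem}\label{abs}
Let $L_\L\ge0$ be self-adjoint operators converging in norm resolvent sense to a self-adjoint operator $L$,
and let $T_\L$ be bounded and symmetric. Suppose that for any $\delta>0$ there is a bounded symmetric
$W_\delta$ such that
\be\label{hyp}
\pm(T_\L-W_\delta)\le\delta(L_\L+1)\qquad\text{for all sufficiently large }\L\,.
\ee
Then $T[\psi]:=\lim_{\delta\downarrow0}\langle\psi,W_\delta\psi\rangle$ exists on $Q(L)$ and is
infinitesimally $L$-form bounded, and $L_\L+T_\L$ converges in norm resolvent sense to the form sum
$L\dotplus T$. For $z>0$ large,
\be\label{res}
(L\dotplus T+z)^{-1}=(L+z)^{-1/2}(1+B_z)^{-1}(L+z)^{-1/2}\,,
\ee
where $B_z$ is the norm limit of $(L_\L+z)^{-1/2}T_\L(L_\L+z)^{-1/2}$.
\end{theorem}
\begin{proof}
Let $z\ge1$, $S_\L:=(L_\L+z)^{-1/2}$ and $S:=(L+z)^{-1/2}$, so that $S_\L\to S$ in norm. By \eqref{hyp},
$\|S_\L(T_\L-W_\delta)S_\L\|\le\delta$ for $\L$ large. Since $S_\L W_\delta S_\L\to SW_\delta S$, the family
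$S_\L T_\L S_\L$ is Cauchy, and its limit satisfies $\|B_z-SW_\delta S\|\le\delta$. Therefore
$T[\psi]=\langle S^{-1}\psi,B_zS^{-1}\psi\rangle$ and
\be\label{TW}
|T[\psi]-\langle\psi,W_\delta\psi\rangle|\le\delta\,(L+1)[\psi]\,.
\ee
So $T$ is infinitesimally form bounded, and the KLMN theorem defines $L\dotplus T$. If also
$z\ge4\|W_{1/4}\|$, then $\|S_\L T_\L S_\L\|\le\frac12$ for $\L$ large. Thus \eqref{res} holds, and its
right hand side is the norm limit of
\[
S_\L(1+S_\L T_\L S_\L)^{-1}S_\L=(L_\L+T_\L+z)^{-1}\,.\qedhere
\]
\end{proof}

\section{Self-adjointness of the sine-Gordon Hamiltonian.}

Fix $\lambda\in\R$ and a bounded measurable function $g\ge0$ on $\M$, with compact support and not almost
everywhere zero. On a circle one can take $g=1$. We set
\[
\Delta:=\frac{\beta^2}{4\pi}\,,\qquad\kappa_{t,x}:=\chi_\L e^{-t\omega}\delta_x\,,\qquad
\ell(t,x):=t+|x|+\frac1\L\,,
\]
\[
K(t,x):=\int_{|k|\le\L}e^{-t\omega+ikx}dk\,,\qquad
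C(t,x):=\int_{|k|\le\L,\ \omega>0}\frac{e^{-t\omega+ikx}}{2\omega}\,dk\,.
\]
These quantities depend on $\L$. Notice that $\kappa_{t,x}\cdot\kappa_{t',x'}=K(t+t',x-x')$ and that
\be\label{contr}
\Big|\int G(x)\,\kappa_{t,x}\,dx\Big|=|\chi_\L e^{-t\omega}G|\le|G|\,,\qquad G\in\h\,.
\ee
The cutoff Hamiltonian is the bounded perturbation of $H_0$ given by
\[
H_\L:=H_0+\lambda V_\L\,,\qquad
V_\L:=e^{\beta^2C(0,0)/2}\int g(x)\cos\big(\beta\phi(\kappa_{0,x})\big)\,dx\,.
\]
From now on, space variables range in a fixed compact set.

\begin{lemma}\label{ker}
For $t,t'\in[0,6]$ one has
\[
|K(t,x)|\lesssim\frac1{\ell(t,x)}\,,\qquad
|\partial_tK(t,x)|+|\partial_xK(t,x)|\lesssim\frac1{t(t+|x|)}\,,
\]
\[
C(t,x)=\frac1{2\pi}\log\frac1{\ell(t,x)}+O(1)\,,\qquad
\frac12\int_t^{t'}K(y,x)\,dy=C(t,x)-C(t',x)+O(1)\,.
\]
\end{lemma}
\begin{proof}
By summation or integration by parts,
\[
\Big|\int\gamma(k)e^{ikx}dk\Big|\lesssim
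\min\big\{\|\gamma\|_{L^1},\ |x|^{-1}\mathrm{Var}(\gamma)\big\}\,,
\]
where $\mathrm{Var}$ is the total variation. For $K$ one has $\|\gamma\|_{L^1}\lesssim\min\{\L,1/t\}$ and
$\mathrm{Var}(\gamma)\lesssim1$. For its derivatives one has $\|\gamma\|_{L^1}\lesssim t^{-2}$ and
$\mathrm{Var}(\gamma)\lesssim t^{-1}$.

In $C$, the modes $|k|\le1/\ell$ give $\frac1{2\pi}\log\frac1\ell+O(1)$, because
$|e^{-t\omega+ikx}-1|\lesssim\ell\omega$. The other modes give $O(1)$: for them
$\mathrm{Var}(\gamma)\lesssim\ell$, and $\|\gamma\|_{L^1}\lesssim1$ whenever $|x|\le\ell/3$. The last formula
is exact, except for the contribution of the zero mode when $m=0$.
\end{proof}

For a charge $q=\pm1$ we define
\[
\e_q(t,x):=w(t)\,e^{iq\beta\phi(\kappa_{t,x})}\,,\qquad
w(t):=\exp\Big(\frac{\beta^2}2\Big(C(0,0)-\int_0^tK(2y,0)\,dy\Big)\Big)\,.
\]
By \eqref{mehler}, writing $x_{ij}:=x_i-x_j$,
\be\label{gas}
P_\tau\prod_j\e_{q_j}(t_j,x_j)=\prod_j\e_{q_j}(t_j+\tau,x_j)\,\prod_{i<j}I_{ij}(\tau)\,,
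\ee
\[
I_{ij}(\tau):=\exp\Big(-\beta^2q_iq_j\int_0^\tau K(t_i+t_j+2y,x_{ij})\,dy\Big)\,.
\]
By Lemma \ref{ker}, for the bounded times used below,
\be\label{wI}
w(t)\asymp\Big(t+\frac1\L\Big)^{-\Delta},\qquad
I_{ij}(\tau)\asymp\Big(1+\frac{\tau}{\ell(t_i+t_j,x_{ij})}\Big)^{-2\Delta q_iq_j}\,.
\ee
Moreover $\e_q(t,x)=P_t\e_q(0,x)$, and $\e_q(0,x)$ is a Wick exponential. Hence $\e_q(t,x)$ is a martingale
in $\L$ with respect to $\Pi_\L$.

Let $d\xi$ denote the measure $\frac12g(x)\,dt\,dx$ on $[0,1]\times\M$, summed over $q=\pm1$. We introduce
the real regular functions
\[
F_\L:=-\lambda\int_0^1P_tV_\L\,dt=-\lambda\int\e_q(t,x)\,d\xi\,,\qquad U_\L:=\tfrac12|X_\L|^2\,,
\]
where
\be\label{X}
X_\L:=\nabla F_\L=-i\lambda\beta\int q\,\kappa_{t,x}\,\e_q(t,x)\,d\xi\,,
\ee
and we set
\be\label{ET}
E_\L:=\int U_\L\,d\mu\,,\qquad T_\L:=E_\L-U_\L+\lambda P_1V_\L\,.
\ee
Let $D_\L\psi:=\nabla\psi-X_\L\psi$ and $\wH_\L:=\frac12D_\L^*D_\L$. Expanding the square gives
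$\wH_\L=H_0+U_\L-H_0F_\L$. Since $H_0F_\L=-\lambda(V_\L-P_1V_\L)$, one gets
\be\label{split}
H_\L+E_\L=\wH_\L+T_\L\,.
\ee
In particular, $\wH_\L-H_0$ is a bounded function of the modes $|k|\le\L$.

Until Subsection \ref{thr} we suppose that $\beta^2<6\pi$, that is, $\Delta<\frac32$. We fix exponents
\[
\max\{\Delta,1\}<b<a<\tfrac32\,,\qquad\eta:=a-b\,,\qquad0<\sigma<3-2b\,.
\]
All the lengths involved are bounded, so $\Delta$ can be replaced by $b$ in the upper bounds for $w$ and, when
$q_i\ne q_j$, for $I_{ij}$.

\begin{lemma}\label{FX}
For any $p<\infty$, $F_\L$ and $e^{F_\L}$ converge in $L^p(\mu)$ to $F$ and $e^F$, and $X_\L$ converges in
$L^p(\mu;\h_{(\sigma-1)/2})$ to $X=\nabla F$. For any $\delta>0$ there is $c_\delta$ such that, for all
$\L\le\infty$ (with $X_\infty:=X$) and all $\psi\in Q(N)$,
\be\label{XN}
\int|X_\L|^2_{(\sigma-1)/2}\,|\psi|^2d\mu\le\delta N[\psi]+c_\delta\|\psi\|^2\,.
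\ee
\end{lemma}
\begin{proof}
By \eqref{contr}, \eqref{gas} and \eqref{wI}, for $0<\tau\le1$,
\[
\|P_\tau F_\L\|_\infty+\|\nabla P_\tau F_\L\|_\infty\lesssim\int_0^1(t+\tau)^{-b}dt\lesssim\tau^{1-b}\,.
\]
This is square integrable in $\tau$. By Lemma \ref{sub}, the martingale $F_\L$ is uniformly subgaussian,
and the claims on $F_\L$ follow.

The Fourier transform of $X_\L$ is
\[
\hat X_\L(k)=-i\lambda\beta\int q\,e^{-t\omega(k)-ikx}\,\e_q(t,x)\,d\xi\quad\text{if }|k|\le\L\,,
\]
and it vanishes otherwise. It is a martingale for $\L\ge|k|$ and, as above,
\[
\|P_\tau\hat X_\L(k)\|_\infty+\|\nabla P_\tau\hat X_\L(k)\|_\infty\lesssim
\int_0^1e^{-t\omega(k)}(t+\tau)^{-b}dt\,.
\]
By Minkowski's inequality, the $L^2(0,1)$ norm in $\tau$ of the right hand side is
\[
\lesssim\int_0^1e^{-t\omega(k)}t^{1/2-b}dt\lesssim\langle k\rangle^{b-3/2}\,.
\]
We apply Lemma \ref{sub} to the real and imaginary parts of $\hat X_\L(k)$. They are $(M,v)$-subgaussian with
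$M+\sqrt v\lesssim\langle k\rangle^{b-3/2}$. For any $\epsilon\in(0,1)$, they are also $(M,v)$-subgaussian with
$M\lesssim\epsilon^{1-b}$ and $v\lesssim\epsilon^{3-2b}$.

The function $\langle k\rangle^{\sigma-1}\langle k\rangle^{2b-3}$ is integrable. So the first bound gives the
convergence of $X_\L$, by martingale convergence at fixed $k$ and dominated convergence in $k$. One has
$X=\nabla F$ because the form $N$ is closed. To get \eqref{XN}, use part 1) of Lemma \ref{sub} with the first
bound for $|k|>k_0$ and with the second one for $|k|\le k_0$, taking $k_0$ large and then $\epsilon$ small.
\end{proof}

\begin{lemma}\label{cond}
Let $f:=F-F_\L$, and let $v$ be a real $\chi_\L\h$-valued function of the modes $|k|\le\L$. Then, for all
$\theta\in\R$,
\[
\Pi_\L e^{\theta f}\le\exp(c\,\theta^2\L^{2b-3})\,,\qquad
\Pi_\L e^{\theta\,v\cdot\nabla f}\le\exp(c\,\theta^2|v|^2\L^{2b-3})\,.
\]
\end{lemma}
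\begin{proof}
We freeze the modes $|k|\le\L$, so that $v$ is constant. For $\L'=2^j\L$, $j\ge0$, let
$f_j:=F_{2\L'}-F_{\L'}$. Both $f_j$ and $v\cdot\nabla f_j$ are annihilated by $\Pi_{\L'}$. At the cutoff
$2\L'$ one has $w\lesssim\L'^{\,b}$, while $\|(1-\chi_{\L'})e^{-t\omega}\|\le e^{-t\L'}$. Hence \eqref{X} gives
\[
\|(1-\chi_{\L'})\nabla f_j\|_\infty\lesssim\L'^{\,b-1}\,,\qquad
\|(1-\chi_{\L'})\nabla(v\cdot\nabla f_j)\|_\infty\lesssim\L'^{\,b-1}|v|\,.
\]
In the second bound we used that $x\mapsto v\cdot\kappa_{t,x}$ has norm at most $|v|$ in $\h$. By
\eqref{conc},
\[
\Pi_{\L'}e^{\theta f_j}\le\exp(c\,\theta^2\L'^{\,2b-3})\,,
\]
and the same holds for $v\cdot\nabla f_j$ with an extra factor $|v|^2$ in the exponent. We conclude by taking
the conditional expectations one after the other, since $\sum_j(2^j\L)^{2b-3}\lesssim\L^{2b-3}$.
\end{proof}

We can now carry out the first step. For $\psi\in Q(N)$, Lemma \ref{FX} defines
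$D\psi:=\nabla\psi-X\psi$ as an element of $L^2(\mu;\h_{-1/2})$. We also write $D_\infty:=D$ and
$\wH_\infty:=\wH$.

\begin{theorem}\label{first}
The form $\wH[\psi]:=\frac12\|D\psi\|^2$, with domain
\be\label{dom}
Q(\wH):=\{\psi\in Q(N):\ \nabla\psi-\psi\nabla F\in L^2(\mu;\h)\}\,,
\ee
is closed and densely defined. Moreover
\be\label{NH}
N_\sigma\lesssim\wH_\L+1\,,\qquad1\le\L\le\infty\,,
\ee
and
\[
\|(\wH_\L+1)^{-1}-(\wH+1)^{-1}\|\lesssim\L^{-\sigma/2}\,.
\]
\end{theorem}
\begin{proof}
By \eqref{XN} with $\delta=\frac12$,
\[
N_\sigma[\psi]\le\|D_\L\psi\|^2+\tfrac12N[\psi]+c\|\psi\|^2\,.
\]
Since $N\le N_\sigma$, this gives \eqref{NH}. The form $\wH$ is then closed, because $D$ is continuous from
$Q(N)$ to $L^2(\mu;\h_{-1/2})$. If $u$ is a trigonometric polynomial, then $e^Fu\in Q(N)$ by Lemma \ref{FX},
and $D(e^Fu)=e^F\nabla u$. Such vectors are dense: if $\psi$ is orthogonal to all of them, the finite measure
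$\bar\psi e^F\mu$ has vanishing Fourier transform.

Now let $f:=F-F_\L$ and let $u$ be a trigonometric polynomial in the modes $|k|\le\L$. Then $v:=D_\L u$ is a
bounded $\chi_\L\h$-valued function of the same modes, and $D(e^fu)=e^fv$. For any $\psi\in Q(N)$,
\[
\langle D\psi,e^fv\rangle=\langle\psi,e^f(D_\L^*v-2\,v\cdot\nabla f)\rangle\,.
\]
Indeed, this is an integration by parts when $F$ is replaced by $F_{\L'}$ and $\psi$ is a trigonometric
polynomial, and it passes to the limit by Lemma \ref{FX}. Therefore $e^fu$ is in the domain of $\wH$ and
\[
\wH e^fu=e^f(\wH_\L u-v\cdot\nabla f)\,.
\]
With $R:=(\wH+1)^{-1}$, $R_\L:=(\wH_\L+1)^{-1}$ and $h:=(\wH_\L+1)u$, this can be rewritten as
\be\label{diff}
(R-R_\L)h=R(1-e^f)h+(e^f-1)u+R\,e^f\,v\cdot\nabla f\,.
\ee
By Lemma \ref{cond}, together with $\Pi_\L e^f\ge1$ and the Cauchy--Schwarz inequality,
\[
\Pi_\L(e^f-1)^2\lesssim\L^{2b-3}\,,\qquad\Pi_\L|e^fv\cdot\nabla f|^2\lesssim\L^{2b-3}|v|^2\,.
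\]
The functions $h$, $u$, $v$ depend only on the modes $|k|\le\L$, and $\|u\|+\|v\|\lesssim\|h\|$. So
\eqref{diff} has norm $\lesssim\L^{b-3/2}\|h\|$. The vectors $h$ are dense in $\Pi_\L\F$, whence
\[
\|(R-R_\L)\Pi_\L\|\lesssim\L^{b-3/2}\le\L^{-\sigma/2}\,.
\]
Finally, both $R(1-\Pi_\L)$ and $R_\L(1-\Pi_\L)$ have norm $\lesssim\L^{-\sigma/2}$, by \eqref{gap} and
\eqref{NH}.
\end{proof}

The second step rests on the following estimates for two and three charges.

\begin{lemma}\label{three}
For $s,\tau\in(0,1]$, let $Y_s:=X_\L\cdot\nabla P_sU_\L$. Then
\be\label{two}
\|\nabla P_sU_\L\|_\infty\lesssim s^{2-2a}\,,
\ee
\be\label{thr3}
\|P_\tau Y_s\|_\infty+\|\nabla P_\tau Y_s\|_\infty\lesssim s^{2-2a}\,\tau^{1-a}\,.
\ee
For fixed $s$, $\nabla P_sU_\L$ converges in $L^2(\mu;\h)$ as $\L\uparrow\infty$.
\end{lemma}
\begin{proof}
Put $u_j:=t_j+1/\L\in(0,2]$ and $r:=u_1+u_2+|x_{12}|$. We use the elementary bounds
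\be\label{el1}
\int\frac{dx}{u+|x|}\lesssim u^{-\eta}\,,\qquad
\int_0^2\frac{u^{-\gamma}\,du}{(u+s)^b}\lesssim s^{1-b-\gamma}\quad(\gamma=0,\eta)\,,
\ee
and, since $1<b<\frac32$,
\be\label{el2}
\int r^{-1-2b}\min\Big\{1,\frac rs\Big\}\,du_1\,du_2\,dx_{12}
\lesssim\int_0^\infty r^{1-2b}\min\Big\{1,\frac rs\Big\}\,dr\lesssim s^{2-2b}\,.
\ee

\emph{Two charges.} By \eqref{X} and \eqref{gas}, $\nabla P_sU_\L$ is a constant multiple of
\[
\iint q_1q_2\,K(t_1+t_2,x_{12})\,I_{12}(s)\,\big(q_1\kappa_{t_1+s,x_1}+q_2\kappa_{t_2+s,x_2}\big)
\prod_{j=1}^2\e_{q_j}(t_j+s,x_j)\,d\xi_j\,.
\]
We fix the charges, the times and $x_{12}$, and integrate first over $x_1$. By \eqref{contr}, the vector in
parentheses then contributes a bounded factor to the norm in $\h$. If $q_1\ne q_2$, it contributes at most a
constant times
\[
\sup_k\big|e^{-(t_1+s)\omega}-e^{-(t_2+s)\omega+ikx_{12}}\big|\lesssim\min\{1,r/s\}\,.
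\]
If $q_1=q_2$ or $r\ge s$, then $I_{12}(s)\lesssim1$ and the remaining integrand is
\[
\lesssim r^{-1}(u_1+s)^{-b}(u_2+s)^{-b}\,.
\]
Its integral is $\lesssim s^{2-2b-\eta}$ by \eqref{el1}. In the other case $I_{12}(s)\lesssim(s/r)^{2b}$, so the
integrand is $\lesssim r^{-1-2b}\,r/s$, and \eqref{el2} applies. This proves \eqref{two}.

For fixed $s$, both bounds are dominated by a multiple of the integrable function
$(t_1+t_2+|x_{12}|)^{-2b}$, which does not depend on $\L$. For $t_1+t_2>0$ the integral over $x_1$ converges in
$L^2(\mu;\h)$ as $\L\uparrow\infty$. So the last claim follows by dominated convergence.

\emph{Three charges.} Pairing the above formula with \eqref{X} introduces a third charge and the factor
\[
J:=q_1K(t_1+s+t_3,x_{13})+q_2K(t_2+s+t_3,x_{23})\,.
\]
With $r_j:=u_j+u_3+s+|x_{j3}|$, $j=1,2$, Lemma \ref{ker} gives $|J|\lesssim1/r_1+1/r_2$. The bound on the
derivatives of $K$, integrated along a segment from $(t_1,x_1)$ to $(t_2,x_2)$, also gives
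\be\label{dip}
\int|J|\,dx_3\lesssim s^{-\eta}\min\{1,r/s\}\qquad\text{if }q_1\ne q_2\,.
\ee
By \eqref{gas}, $P_\tau Y_s$ is an integral, with respect to $d\xi_1d\xi_2d\xi_3$, of exponentials of modulus one
against a kernel $\mathcal K$ which depends on the $x_j$ only through their differences. By \eqref{wI},
\[
|\mathcal K|\lesssim\frac{|J|}{r}\,\big((u_1+s+\tau)(u_2+s+\tau)(u_3+\tau)\big)^{-b}
\prod_{i<j}\vartheta_{ij}^{-2\Delta q_iq_j}\,,
\]
\[
\vartheta_{12}:=1+\frac{s+\tau}r\,,\qquad\vartheta_{j3}:=1+\frac\tau{r_j}\,.
\]
Taking the gradient inserts a sum of three vectors $\pm i\beta\kappa_{\,\cdot\,,x_j}$. Each of them is handled by
\eqref{contr}, integrating first over $x_j$ at fixed differences. So both norms in \eqref{thr3} are bounded by
a constant times
\[
\sum_{q_1,q_2,q_3}\int|\mathcal K|\,du_1du_2du_3\,dx_2dx_3\,,\qquad x_1=0\,.
\]

We claim that each $\vartheta_{ij}$ is at least a constant times the smaller of the other two. For
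$\vartheta_{12}$ this follows from $r\le r_1+r_2$. For $\vartheta_{23}$ we use $r_2\le r+r_1$. If $r\le r_1$, then
$r_2\le2r_1$ and $\vartheta_{23}\gtrsim\vartheta_{13}$. If $r>r_1$, then $r_2\le2r$ and $s<r$, so that
$\vartheta_{23}\gtrsim\vartheta_{12}$. The case of $\vartheta_{13}$ is symmetric.

Among three charges, either all pairs have equal signs or exactly one pair does. Hence the claim gives
\[
\prod_{i<j}\vartheta_{ij}^{-2\Delta q_iq_j}\lesssim\Theta^{2b}\,,\qquad
\Theta:=\max\{\vartheta_{13},\ \vartheta_{23},\ \vartheta_{12}\mathbf 1_{q_1\ne q_2}\}\,.
\]
Up to exchanging the indices $1$ and $2$, there are three regions.

1) $\Theta\le2$. Here
\[
|\mathcal K|\lesssim r^{-1}(r_1^{-1}+r_2^{-1})\,(u_1+s)^{-b}(u_2+s)^{-b}(u_3+\tau)^{-b}\,.
\]
By \eqref{el1}, the integral over $x_3$ gives $s^{-\eta}$ and the one over $x_2$ gives $u_2^{-\eta}$. The total is
$\lesssim s^{2-2b-2\eta}\tau^{1-b}$.

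2) $\Theta=\vartheta_{12}>2$ and $q_1\ne q_2$. Here $\Theta\le2(s+\tau)/r$, so that
\[
|\mathcal K|\lesssim r^{-1-2b}\,|J|\,(u_3+\tau)^{-b}\,.
\]
By \eqref{dip}, \eqref{el2} and \eqref{el1}, the total is $\lesssim s^{2-2b-\eta}\tau^{1-b}$.

3) $\Theta=\vartheta_{13}>2$. Here $r_1\le r_2$ and $\Theta\le2\tau/r_1$, so that
\[
|\mathcal K|\lesssim r^{-1}(u_2+\tau)^{-b}\,r_1^{-1-2b}\,.
\]
The integral over $x_2$ and $u_2$ gives $\tau^{1-b-\eta}$. The one over $u_1,u_3,x_3$ is
$\lesssim\int_0^\infty(s+\rho)^{-1-2b}\rho^2d\rho\lesssim s^{2-2b}$.

Since $b+\eta=a$, each region contributes $\lesssim s^{2-2a}\tau^{1-a}$.
\end{proof}

We are now ready for the main result.

\begin{theorem}\label{main}
Let $\beta^2<6\pi$ and $\lambda\in\R$, and let $E_\L$ be as in \eqref{ET}. There is a symmetric form $T$ on
$Q(\wH)$, infinitesimally $\wH$-form bounded, such that
\[
\lim_{\L\uparrow\infty}\,(H_0+\lambda V_\L+E_\L)=H:=\wH\dotplus T\qquad\text{in norm resolvent sense.}
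\]
The operator $H$ is self-adjoint and bounded from below, and its resolvent is given by \eqref{res} with
$L=\wH$. Its form domain is \eqref{dom}, and it is contained in $Q(N_\sigma)$ for any
$0<\sigma<\min\{1,3-\beta^2/2\pi\}$.
\end{theorem}
\begin{proof}
By \eqref{split} and Theorems \ref{abs} and \ref{first}, we only have to check \eqref{hyp} with $L_\L=\wH_\L$.

Let $\psi$ be a trigonometric polynomial and $0<\epsilon\le1$. One has
\[
U_\L-P_\epsilon U_\L=\int_0^\epsilon H_0P_sU_\L\,ds\,,\qquad
\nabla|\psi|^2=2\,\mathrm{Re}(\bar\psi D_\L\psi)+2X_\L|\psi|^2\,.
\]
So an integration by parts gives
\[
\langle\psi,(U_\L-P_\epsilon U_\L)\psi\rangle
=\int_0^\epsilon\Big(\mathrm{Re}\langle\psi\,\nabla P_sU_\L,D_\L\psi\rangle+\langle\psi,Y_s\psi\rangle\Big)\,ds\,.
\]
The first term is bounded by means of \eqref{two}. Since $\tau^{1-a}$ is square integrable on $(0,1)$,
\eqref{thr3} and Lemma \ref{sub} give
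\[
\|Y_s\psi\|\lesssim s^{2-2a}\|(N+1)^{1/2}\psi\|\,.
\]
Using \eqref{NH}, and setting $T^\epsilon_\L:=E_\L-P_\epsilon U_\L+\lambda P_1V_\L$, we obtain
\be\label{small}
\pm(T_\L-T_\L^\epsilon)\lesssim\epsilon^{3-2a}\,(\wH_\L+1)\,.
\ee

Now fix $\epsilon$. The function $E_\L-P_\epsilon U_\L$ has mean zero. By Lemma \ref{three} and \eqref{herbst}, it
is uniformly subgaussian and converges in $L^2(\mu)$. The function $P_1V_\L$ is a uniformly bounded martingale.
Hence $T_\L^\epsilon$ is uniformly subgaussian and converges in $L^2(\mu)$ to some $T^\epsilon$. Let
$W^n:=T^\epsilon\mathbf 1_{|T^\epsilon|\le n}$. For any $\theta>0$, by uniform integrability,
\[
\lim_{n,\L\uparrow\infty}\int e^{\theta|T_\L^\epsilon-W^n|}\,d\mu=1\,.
\]
Thus, by \eqref{lsi} and \eqref{NH}, for $n$ and $\L$ sufficiently large,
\[
|T_\L^\epsilon-W^n|\lesssim\theta^{-1}(\wH_\L+1)\,,
\]
with a constant independent of $\epsilon$ and $\theta$. Together with \eqref{small}, this gives \eqref{hyp} with
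$W_\delta=W^n$, by choosing $\epsilon$ small, $\theta$ large and then $n$ large.

The last statement follows from \eqref{NH}, since $b$ can be taken arbitrarily close to $\max\{\Delta,1\}$.
\end{proof}

\begin{remark}
The form $T$ is explicit. Letting $n\uparrow\infty$ and then $\theta\uparrow\infty$ in \eqref{TW} gives
$T[\psi]=\lim_{\epsilon\downarrow0}\int T^\epsilon|\psi|^2d\mu$ for all $\psi\in Q(\wH)$.
\end{remark}

\begin{remark}
One has
\be\label{E}
E_\L=\langle F_\L,H_0F_\L\rangle=\lambda^2\int_0^1\langle V_\L,(P_t-P_{t+1})V_\L\rangle\,dt\,.
\ee
The operator $H_0$ has a spectral gap and $P_{1/2}V_\L$ converges in $\F$. Hence $E_\L$ differs by a convergent
constant from the usual second order counterterm $\lambda^2\langle V_\L^\perp,H_0^{-1}V_\L^\perp\rangle$, where
$V_\L^\perp:=V_\L-\int V_\L d\mu$.
\end{remark}

\begin{remark}
If $\M$ is a circle, then $N_\sigma$ has compact resolvent for $\sigma>0$, and so does $H$. Therefore, for every
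$n$, the $n$-th eigenvalue of $H_\L+E_\L$ converges to the $n$-th eigenvalue of $H$. In particular, all the
excitation energies of $H_\L$ converge whenever $\beta^2<6\pi$.
\end{remark}

To go further we need the two-point function. The next lemma holds with no upper bound on $\beta$.

\begin{lemma}\label{2pt}
If $\Delta>\frac12$ and $0\le t\le2$, then
\[
\langle V_\L,P_tV_\L\rangle\asymp(t+1/\L)^{1-2\Delta}\,,\qquad\|H_0V_\L\|^2\lesssim\L^{2\Delta+1}\,.
\]
\end{lemma}
\begin{proof}
Let $\Gamma(t,x):=C(0,x)-\frac12\int_0^tK(y,x)\,dy$. By \eqref{mehler},
\[
\langle V_\L,P_tV_\L\rangle=\frac12\iint g(x)g(x')
\Big(e^{\beta^2\Gamma(t,x-x')}+\mathbf 1_{m>0}\,e^{-\beta^2\Gamma(t,x-x')}\Big)dx\,dx'\,.
\]
By Lemma \ref{ker}, the expression in parentheses is $\asymp\ell(t,x-x')^{-2\Delta}$. The autocorrelation of $g$
is nonnegative, continuous and positive at the origin, and the first claim follows. The second one follows by
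differentiating twice at $t=0$, since $|\partial_t\Gamma|\lesssim\L$ and $|\partial_t^2\Gamma|\lesssim\L^2$.
\end{proof}

Beyond $4\pi$, the domain of $H$ is singular in the same way as that of the Nelson Hamiltonian (compare with
\cite{GW}, \cite{LS}, \cite{P}).

\begin{corollary}\label{sing}
If $4\pi\le\beta^2<6\pi$ and $\lambda\ne0$, then $E_\L\to+\infty$ and $Q(H)\cap Q(H_0)=\{0\}$.
\end{corollary}
\begin{proof}
By \eqref{E} and Lemma \ref{2pt}, for $\L$ large, $E_\L\asymp\log\L$ if $\Delta=1$ and
$E_\L\asymp\L^{2\Delta-2}$ if $\Delta>1$.

Let $\psi\in Q(H)\cap Q(H_0)$, so that $X\psi=\nabla\psi-D\psi\in L^2(\mu;\h)$. Let $v:=X_\L/|X_\L|$, with
$v:=0$ where $X_\L=0$. Then
\[
|X_\L|=v\cdot X-v\cdot\nabla(F-F_\L)\,.
\]
By Lemma \ref{cond} the last term is uniformly subgaussian. So $\|X_\L\psi\|$ is bounded in $\L$ by Lemma
\ref{sub}, and hence $\langle\psi,U_\L\psi\rangle$ and $\wH_\L[\psi]$ are bounded. By \eqref{hyp},
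$\langle\psi,T_\L\psi\rangle$ is bounded too. By \eqref{ET}, $E_\L\|\psi\|^2$ is then bounded, which forces
$\psi=0$.
\end{proof}

\subsection{The threshold $\beta^2=6\pi$.}\label{thr}
We now show that the restriction on $\beta$ in Theorem \ref{main} cannot be relaxed. The reason is that, for
$\beta^2\ge6\pi$, the energy distribution of the Fock vacuum spreads over an interval of diverging length.

\begin{theorem}\label{no}
Let $\beta^2\ge6\pi$ and $\lambda\ne0$. There are no sequences $\L_n\uparrow\infty$ and $E_n\in\R$ such that
$H_{\L_n}+E_n$ converges in strong resolvent sense to a self-adjoint operator in $\F$.
\end{theorem}
\begin{proof}
We first show that
\be\label{four}
\|V_\L\|_4^4\lesssim\L^{4\Delta-2}\,.
\ee
The left hand side is bounded by a constant times
\[
\sum_{q_1,\dots,q_4}\int\exp\Big(-\beta^2\sum_{i<j}q_iq_j\,C(0,x_{ij})\Big)\prod_jg(x_j)\,dx_j\,.
\]
We use Onsager's electrostatic argument (see, e.g., \cite{JSW}). Let $d_j$ be the distance from $x_j$ to the
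nearest other point, and let $M_j:=\max\{1,(d_j+1/\L)^{-1}\}$. Denote by $C_M$ the function $C(0,\cdot)$ with
cutoff $M$. Then
\[
\sum_{i,j}q_iq_j\,C_{\min\{M_i,M_j\}}(x_{ij})\ge0\,,
\]
since this is the variance of a sum of Gaussian fields with cutoffs $M_j$. For $i\ne j$ one has
$1/\L\le1/\min\{M_i,M_j\}\le|x_{ij}|+1/\L$, so that $C_{\min\{M_i,M_j\}}(x_{ij})=C(0,x_{ij})+O(1)$ by Lemma
\ref{ker}. Hence the exponential above is
\[
\lesssim\prod_je^{\beta^2C_{M_j}(0)/2}\lesssim\prod_j(d_j+1/\L)^{-\Delta}\,.
\]
Now join each point to its nearest neighbour. Almost everywhere, the resulting graph is either made of two pairs
of mutual neighbours, or it is a tree with exactly one such pair. Integration over the edge of a mutual pair gives
$\L^{2\Delta-1}$, and over any other edge it gives $\L^{\Delta-1}$. The two cases contribute $\L^{4\Delta-2}$ and
$\L^{4\Delta-3}$, which proves \eqref{four}.

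Let $Z$ and $Z'$ be independent random variables whose law is the spectral measure of $H_\L$ in the vacuum vector
$1$, and put $\nu:=\L^{2\Delta-1}$. One has $H_\L1=\lambda V_\L$ and
$H_\L^21=\lambda H_0V_\L+\lambda^2V_\L^2$. By Lemma \ref{2pt} and \eqref{four},
\[
\mathbb EZ=O(1)\,,\qquad\mathbb EZ^2\asymp\nu\,,\qquad
\mathbb EZ^4\lesssim\L^{2\Delta+1}+\L^{4\Delta-2}\lesssim\nu^2\,.
\]
The last inequality is where $\Delta\ge\frac32$ is used. For $\L$ large, therefore, $\mathbb E(Z-Z')^2\asymp\nu$
and $\mathbb E(Z-Z')^4\lesssim\nu^2$. By the Paley--Zygmund inequality there is $c>0$ such that
\[
\mathbb P\big(|Z-Z'|^2\ge c\nu\big)\ge c\,.
\]
If $H_{\L_n}+E_n$ converged in strong resolvent sense to a self-adjoint operator, the laws of $Z+E_n$ would
converge weakly to a probability measure. The laws of $Z-Z'$ would then be tight. This is impossible, because
$\nu\to\infty$.
\end{proof}

\end{document}
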